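\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,booktabs,hyperref}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\vert{#1}\right\vert}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\divi}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
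\title{A linear bound for anti-pluricanonical maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that on an $\eps$-log canonical Fano variety of dimension $n$ the system $\abs{-mK_X}$ is birational for all $m\ge C(n)/\eps$, and that the anticanonical degree is at least $c(n)\eps^n$. Both orders in $\eps$ are optimal in every dimension $n\ge2$, so this determines the rate in Birkar's effective birationality theorem. We also find the optimal order, $\eps^{-4}$, for birationality of the multiples of a Weil divisor on a del~Pezzo surface.
\end{abstract}
\maketitle

\section{Introduction}
A normal projective variety $X$ with klt singularities is \emph{weak Fano} if $-K_X$ is nef and big, and \emph{Fano} if $-K_X$ is ample. For $0<\eps\le1$, a pair $(X,\Delta)$ is \emph{$\eps$-lc} if its log discrepancy $a(E,X,\Delta)$ is at least $\eps$ for every prime divisor $E$ on or over $X$. Birkar~\cite[Theorem~1.2]{B19} proves that there is an integer $m=m(n,\eps)$ for which $\abs{-mK_X}$ defines a birational map whenever $X$ is an $\eps$-lc weak Fano variety of dimension $n$. This is one of the main steps towards the boundedness of these varieties~\cite{B21}. The integer $m(n,\eps)$ must grow as $\eps$ tends to zero, and the theorem does not say how fast.

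In this paper we determine that rate in every dimension. The results for anti-pluricanonical maps, for degrees, and for polarised surfaces are Theorems~\ref{thm!bir},~\ref{thm!vol}, and~\ref{thm!surf} below. All three follow from one estimate for Seshadri constants on log Calabi--Yau pairs, which we prove in~\S\ref{sec!est} and apply in~\S\ref{sec!app}. The toric case, in~\S\ref{sec!toric}, shows where the estimate comes from and why it cannot be improved.

The outline of the proof is that of Birkar~\cite[\S4]{B19}, who builds on Hacon--McKernan--Xu~\cite{HMX13,HMX14}: restrict to a moving non-klt centre, pass to a bounded birational model of the centre, and bound log canonical thresholds there. We carry a bounded complement along to that model. Its log discrepancies lie in $\frac1N\Z$, with $N$ independent of $\eps$, and this forces one of its log canonical places to appear on the model as a divisor. The hypothesis on singularities is used only at that divisor, which is why $\eps$ enters to the first power. To select the centre we use the successive minima of Ambro--Ito~\cite{AI}.

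All varieties are complex, all divisors have rational coefficients, and our terminology for pairs is that of~\cite{KM}. An \emph{lc place} of a pair is a prime divisor, on or over the variety, of log discrepancy zero.

\subsection{Anti-pluricanonical maps}
We call a linear system \emph{birational} if the rational map that it defines is birational onto its image.

\begin{thm}[Anti-pluricanonical maps]\label{thm!bir}
For each $n$ there is a constant $C=C(n)$ with the following property. If $X$ is an $\eps$-lc weak Fano variety of dimension $n$, then $\abs{-mK_X}$ is birational for every integer $m\ge C/\eps$.
\end{thm}

There is no condition on the Picard number and no divisibility condition on $m$. The Cartier index of $K_X$ can be much larger than $1/\eps$: it has order $\eps^{-n}$ in Example~\ref{eg!quot}. The theorem extends to varieties of Fano type; see Corollary~\ref{cor!type}.

\subsection{Degrees and Seshadri constants}
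Let $L$ be a nef and big $\Q$-divisor on an $n$-dimensional projective variety $X$. We write
\[
\sigma(L)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC},\qquad\text{where $x\in X$ is very general,}
\]
for its \emph{Seshadri constant}; the infimum is over irreducible curves. It is positive, it is unchanged by birational pullback, and $L^n\ge\sigma(L)^n$. For a finite set $\fR\subset[0,1]\cap\Q$ containing $1$, we write $\Phi(\fR)=\{1-r/k\mid r\in\fR,\ k\in\Z_{>0}\}$. The case $\fR=\{1\}$ gives the standard coefficients.

\begin{thm}[Anticanonical degrees]\label{thm!vol}
For each $n$ and $\fR$ there is a constant $c=c(n,\fR)>0$ with the following property. Let $(X,\Delta)$ be a projective $\eps$-lc pair of dimension $n$, with the coefficients of $\Delta$ in $\Phi(\fR)$ and with $-(K_X+\Delta)$ nef and big. Then
\[
\sigma\bigl(-(K_X+\Delta)\bigr)\ge c\eps\qquad\text{and}\qquad\bigl(-(K_X+\Delta)\bigr)^n\ge c^n\eps^n.
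\]
\end{thm}

Thus every curve through a very general point of an $\eps$-lc Fano variety has anticanonical degree at least $c\eps$. Read the other way, the theorem says that over any Fano variety there is a divisor of log discrepancy at most $c^{-1}\bigl((-K_X)^n\bigr)^{1/n}$. Some condition on $\Delta$ is needed: on $\P^1$, three points of coefficient slightly less than $2/3$ form a $\frac13$-lc pair of arbitrarily small degree.

The closest earlier results are for surfaces. Bie~\cite[Theorem~1.1]{Bie} proves that $K_X^2\ge\eps^2/100$ in Picard number one, using the classification of log del~Pezzo surfaces. For arbitrary Picard number the bound recorded in~\cite[\S1.3]{Bie} has order $\eps^3/\log(1/\eps)$. We know of no earlier lower bound of optimal order that holds for all $\eps$-lc Fano varieties of some dimension $n\ge3$. For the opposite problem, of bounding the degree from above, see Bie--Du--Yu~\cite{BDY}.

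\subsection{Weil divisors on del~Pezzo surfaces}
A Weil divisor can be much less positive than $-K_X$. Bie~\cite[Table~1 and Corollary~1.6]{Bie} gives a polynomial bound for the multiples needed to make such a divisor birational on a log Calabi--Yau surface, and leaves the optimal exponent open, even for del~Pezzo surfaces of Picard number one.

\begin{thm}[Polarised del~Pezzo surfaces]\label{thm!surf}
There are absolute constants $C,c>0$ with the following property. Let $(X,\Delta)$ be a projective $\eps$-lc surface pair with $-(K_X+\Delta)$ nef and big, and let $H$ be a nef and big integral Weil divisor on $X$. Then $\abs{mH}$ is birational for every integer $m\ge C\eps^{-4}$, and $H^2\ge c\eps^8$.
\end{thm}

The exponent $4$ is optimal, as the weighted projective planes in Example~\ref{eg!wps} show. We do not claim that the exponent $8$ is optimal. Table~\ref{tab!surf} compares these bounds with the earlier ones.

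\begin{table}[ht]
\caption{Orders in $\eps$ for $\eps$-lc weak del~Pezzo surfaces of any Picard number, where $\ell=1+\log_2(1/\eps)$. The examples in the last row are those of~\cite[Theorem~1.2]{Bie}.}\label{tab!surf}
\centering
\begin{tabular}{lccc}
\toprule
&Bound in~\cite{Bie}&Bound here&Examples\\
\midrule
Lower bound for $K_X^2$&$\eps^3/\ell$&$\eps^2$&$\eps^2$\\
Birationality of $\abs{mH}$&$\eps^{-11/2}\sqrt{\ell}$&$\eps^{-4}$&$\eps^{-4}$\\
Lower bound for $H^2$&$\eps^9/\ell$&$\eps^8$&$\eps^7$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Toric Fano varieties and lattice width}\label{sec!toric}
Let $X$ be a toric Fano variety with toric boundary $B\in\abs{-K_X}$. A primitive lattice vector $v$ determines a toric divisor $E_v$ over $X$. This is an lc place of $(X,B)$, so $\ord_{E_v}B=a(E_v,X,0)$. On a suitable toric resolution, the closure of a general orbit of the one-parameter subgroup $v$ meets the boundary once on $E_v$ and once on $E_{-v}$. If $X$ is $\eps$-lc, this curve has anticanonical degree
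\[
\ord_{E_v}B+\ord_{E_{-v}}B\ge2\eps.
\]
In other words, the anticanonical polytope has lattice width at least $2\eps$, and the geometry of numbers then bounds its volume below by a constant times $\eps^n$.

On a general Fano variety a complement takes the place of the toric boundary, and a subvariety of small degree through a very general point takes the place of the orbit. The work is to show that this subvariety sees an lc place. Toric varieties also show that the resulting orders are the right ones.

\begin{eg}\label{eg!quot}
Let $n,q\ge2$ and $r=q^n+1$, and let $X=(\P^1)^n/\boldsymbol{\mu}_r$, where the group acts with weights $1,q,\dots,q^{n-1}$. The weights are prime to $r$, so the action is free in codimension one and
\[
(-K_X)^n=\frac{2^nn!}{q^n+1}.
\]
The lattice of $X$ is $\Z^n+\Z\cdot\frac1r(1,q,\dots,q^{n-1})$, and a primitive vector $(x_1,\dots,x_n)$ has log discrepancy $\sum\abs{x_i}$. For any lattice vector the numbers $qx_i-x_{i+1}$ and $qx_n+x_1$ are integers. If every $\abs{x_i}<1/(q+1)$ then these integers vanish, and so does the vector. Hence $X$ is $\frac1{q+1}$-lc.

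If $\abs{-mK_X}$ is birational then $m^n(-K_X)^n\ge1$, so $m\ge q/(2n)$. Likewise $\sigma(-K_X)\le2n/q$. None of the powers of $\eps$ in Theorems~\ref{thm!bir} and~\ref{thm!vol} can therefore be improved.
\end{eg}

\section{The Seshadri estimate}\label{sec!est}
The statement that we prove in this section has no Fano hypothesis.

\begin{thm}[Polarised log Calabi--Yau pairs]\label{thm!main}
For positive integers $n$ and $N$ there is a constant $c=c(n,N)>0$ with the following property. Let $(X,B)$ be a projective lc pair of dimension $n$ with $N(K_X+B)\sim0$, let $L$ be an effective ample $\Q$-divisor, and let $0<\eps\le1$. Suppose that
\begin{enumerate}
\item\label{hyp!place}
$\ord_EL\ge\eps$ for every lc place $E$ of $(X,B)$, and
\item\label{hyp!coeff}
every component of $L$ has coefficient at least $1$ in $B+NL$.
\end{enumerate}
Then $\sigma(L)\ge c\eps$.
\end{thm}

We fix these data, and a canonical divisor $K_X$, for the whole section. Write $\sigma=\sigma(L)$. There is nothing to prove if $\sigma\ge1$, so we assume that $\sigma<1$ and choose an integer $\mu$ with
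\begin{equation}\label{eq!mu}
\frac{3n+N}{\sigma}\le\mu\le\frac{4n+N}{\sigma}.
\end{equation}
The aim is to bound $\mu$ by a constant times $1/\eps$.

\subsection{Separating points}
We start with the usual consequence of vanishing.

\begin{lem}\label{lem!sep}
Let $Y$ be a normal projective variety of dimension $n$, let $M$ be a nef and big $\Q$-divisor with $\sigma(M)>2n$, and let $D\ge M$ be an integral Weil divisor. Then $\abs{K_Y+D}$ is birational.
\end{lem}

\begin{proof}
Let $\pi\colon W\to Y$ be a log resolution of $(Y,M)$. Outside a countable union of proper closed subsets of $W$, which we take to contain $\Supp\pi^*M$, the Seshadri constant of $\pi^*M$ exceeds $2n$. Blow up any two distinct points outside this union, with exceptional divisors $E_1$ and $E_2$. Omitting pullbacks, the divisor
\[
M-nE_1-nE_2=(\tfrac12M-nE_1)+(\tfrac12M-nE_2)
\]
is nef and big. By Kawamata--Viehweg vanishing, $\abs{K_W+\lceil\pi^*M\rceil}$ separates the two points. This system is therefore birational, and $\pi_*(K_W+\lceil\pi^*M\rceil)\le K_Y+D$.
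\end{proof}

Choose a rational number $m$ with $2n/\sigma<m\le3n/\sigma$. By the lemma, the space
\[
V=H^0\bigl(X,K_X+\lceil mL\rceil\bigr)\subset\C(X)
\]
defines a birational map. Hypothesis~\eqref{hyp!coeff} gives $\lceil mL\rceil\le B+(m+N)L$, and $m+N\le\mu$. Hence
\begin{equation}\label{eq!V}
\divi(g)+K_X+B+\mu L\ge0\qquad\text{for all non-zero }g\in V.
\end{equation}

Let $Z$ be the union of $\Sing X$ and the supports of $K_X$, $B$, and $L$. From now on $x\in X$ is a very general point. In particular $x\notin Z$, and near $x$ the map defined by $V$ is an isomorphism onto its image.

\subsection{Subvarieties through a very general point}\label{sec!general}
Every subvariety through $x$ moves, and this allows us to restrict the pair $(X,B)$ to it.

\begin{lem}\label{lem!family}
Let $G\subset X$ be a subvariety through $x$. Then there are a smooth projective morphism $U\to T$ of smooth varieties with $\dim U=n$, a fibre $F$ of this morphism, and a morphism $\varphi\colon U\to X$, such that
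\begin{enumerate}
\item
$\varphi$ maps $F$ birationally onto $G$ and is \'etale at the generic point of $F$;
\item
the support of $\varphi^{-1}(Z)$ is a divisor with simple normal crossings relative to $T$.
\end{enumerate}
\end{lem}

\begin{proof}
The subvarieties of $X$ are the fibres of countably many families. By resolution of singularities, generic smoothness, and Noetherian induction, we may stratify their bases so that each family has a smooth base $T_0$ and is of one of two kinds. A family of the first kind does not dominate $X$, and $x$ lies outside the closure of its image. A family of the second kind has a simultaneous resolution $U_0\to T_0$ for which the preimage of $Z$ has relative simple normal crossings and $U_0\to X$ is smooth at the generic point of every fibre.

So $G$ is the image of the fibre $F$ over a point $t\in T_0$ in a family of the second kind. At a general point of $F$, the tangent space to $T_0$ at $t$ maps onto the normal space of $G$. Choose a smooth locally closed subvariety $T\subset T_0$ through $t$ whose tangent space maps isomorphically, and restrict the family to $T$.
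\end{proof}

When $G=X$ we take $T$ to be a point and $U=F$ to be a log resolution. In all cases $\varphi$ is dominant and generically finite, and we define $B_U$ by $K_U+B_U=\varphi^*(K_X+B)$. Neither $B_U$ nor $\varphi^*L$ contains $F$ in its support, so we may set
\[
B_F=B_U|_F\qquad\text{and}\qquad L_F=(\varphi^*L)|_F.
\]
The divisor $L_F$ is effective, nef, and big. The divisor $B_F$ may have negative coefficients. Since $F$ has trivial normal bundle, $N(K_F+B_F)\sim0$.

\begin{lem}\label{lem!disc}
Let $E$ be a prime divisor on or over $F$. Then $a(E,F,B_F)\in\frac1N\Z_{\ge0}$, and if $a(E,F,B_F)=0$ then $\ord_EL_F\ge\eps$.
\end{lem}

\begin{proof}
The log discrepancy lies in $\frac1N\Z$ because $N(K_F+B_F)$ is Cartier.

Let $P\subset U$ be a prime divisor. The restriction of $\ord_P$ to $\C(X)$ is $e\ord_{P'}$, for some integer $e\ge1$ and some prime divisor $P'$ over $X$. By the ramification formula, as in~\cite[Proposition~5.20]{KM}, the coefficient of $P$ in $B_U$ is $1-e\,a(P',X,B)$. This is at most $1$. If it equals $1$ then $\varphi^*L\ge\eps P$, by hypothesis~\eqref{hyp!place}.

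The positive part $B_U^+$ of $B_U$ is supported in $\varphi^{-1}(Z)$, since $X$ is smooth and $B$ is zero outside $Z$. So $B_U^+|_F$ is a boundary with simple normal crossing support, and $B_F\le B_U^+|_F$. It follows that $a(E,F,B_F)\ge0$. If equality holds then the centre of $E$ lies in $P\cap F$ for some component $P$ of $B_U$ of coefficient $1$, and therefore $\ord_EL_F\ge\eps$.
\end{proof}

\subsection{Adjunction}
Let $Y$ be a normal variety and $\Theta$ a $\Q$-divisor with $K_Y+\Theta$ $\Q$-Cartier. A proper subvariety $G\subset Y$ is an \emph{exceptional centre} of $(Y,\Theta)$ if, near the generic point of $G$, the divisor $\Theta$ is effective and the pair is lc with exactly one lc place $E$, whose centre is $G$.

Given a resolution $F\to G$, choose a log resolution of $(Y,\Theta)$ on which $E$ is a divisor and $f\colon E\to F$ is a morphism. Let $K_E+\Theta_E$ be the pullback of $K_Y+\Theta$, with $\Theta_E$ defined by adjunction. For a prime divisor $S\subset F$, let $c_S$ be the largest number for which $(E,\Theta_E+c_Sf^*S)$ has non-negative log discrepancies over the generic point of $S$. The \emph{discriminant}
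\[
\Disc_F(Y,\Theta)=\sum_S(1-c_S)S
\]
depends only on the crepant birational class of $(E,\Theta_E)$ over $F$. We say that a prime divisor over $G$ is \emph{contracted} if its image in $G$ has codimension at least two.

The next result is Kawamata's subadjunction~\cite{Kaw}. For centres that need not be normal, see~\cite[\S8.6]{Kol} and~\cite[Theorem~1.1]{FH}.

\begin{thm}[Subadjunction]\label{thm!sub}
Suppose in addition that $\Theta\ge0$.
\begin{enumerate}
\item\label{sub!eff}
Every prime divisor of $F$ that is not contracted has coefficient $\ge0$ in $\Disc_F(Y,\Theta)$.
\item\label{sub!psef}
If $Y$ and $F$ are projective then $(K_Y+\Theta)|_F-K_F-\Disc_F(Y,\Theta)$ is pseudo-effective: it is the pushforward of a nef divisor from a higher model of $F$.
\end{enumerate}
\end{thm}

Let $G\subset X$ be a subvariety of positive dimension through $x$. We say that $G$ \emph{has cost $\gamma$} if it is an exceptional centre of $(X,B+\Gamma)$ for some effective $\Gamma\sim_\Q\gamma L$. By convention $X$ itself has cost $0$.

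\begin{lem}\label{lem!R}
Suppose that $G$ has cost $\gamma$, and let $F$ be as in~\S\ref{sec!general}. Then there is an effective $\Q$-divisor $R$ on $F$ such that
\begin{enumerate}
\item\label{R!psef}
$(\gamma+N)L_F-R$ is pseudo-effective;
\item\label{R!eff}
every prime divisor of $F$ that is not contracted has coefficient $\ge0$ in $B_F+R$;
\item\label{R!one}
some prime divisor of $F$ has coefficient $\ge1$ in $B_F+R$.
\end{enumerate}
\end{lem}

\begin{proof}
If $G=X$ then $R=NL_F$ has these properties, by hypothesis~\eqref{hyp!coeff}. Suppose that $G\ne X$, and put $\Gamma'=\Gamma+NL$ and $\Theta=B+\Gamma'$. Neither $B$ nor $L$ contains $G$ in its support, so $G$ is an exceptional centre of $(X,\Theta)$; let $E$ be its lc place. The map $\varphi$ is \'etale at the generic point of $F$ and induces an isomorphism of residue fields there. So $F$ is an exceptional centre of both $(U,\varphi^*\Gamma')$ and $(U,B_U+\varphi^*\Gamma')$, and its lc place $E_U$ is unramified and birational over $E$. Set
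\[
R=\Disc_F(U,\varphi^*\Gamma').
\]
This is effective, by Theorem~\ref{thm!sub}\eqref{sub!eff} applied to $F\subset U$.

We have $K_U+B_U+\varphi^*\Gamma'=\varphi^*(K_X+\Theta)$, and taking the residue of a pluricanonical form along $E$ commutes with pullback to $E_U$. Hence the pairs that these two log divisors induce on $E_U$ and $E$ are crepant birational, and they have the same discriminant. Moreover, adding $B_U$ to $\varphi^*\Gamma'$ adds the pullback of $B_F$ to the induced divisor on $E_U$. Therefore
\[
\Disc_F(X,\Theta)=\Disc_F(U,B_U+\varphi^*\Gamma')=B_F+R.
\]
Since $K_X+\Theta\sim_\Q(\gamma+N)L$ and $K_F+B_F\sim_\Q0$, parts~\eqref{R!psef} and~\eqref{R!eff} now follow from Theorem~\ref{thm!sub} applied to $G\subset X$.

For~\eqref{R!one}, let $G_1$ be a component of $G\cap\Supp L$. It exists, and has codimension one in $G$, because $L$ is ample. It lies in a component $P$ of $L$, which has coefficient $\ge1$ in $\Theta$ by hypothesis~\eqref{hyp!coeff}. On the log resolution, both $E$ and the strict transform of $P$ meet the fibre over a general point of $G_1$. By the connectedness theorem~\cite[Theorem~5.48]{KM}, within this fibre $E$ meets another divisor $E'$ of log discrepancy $\le0$. So some component $S'$ of $E\cap E'$ has image containing $G_1$. The image is not $G$, since $G$ is an exceptional centre, and hence it is $G_1$. Thus $S=f(S')$ is a prime divisor of $F$. As $S'$ has coefficient $\ge1$ in $\Theta_E$, we get $c_S\le0$.
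\end{proof}

\subsection{A bounded model}
We control the degree of the boundary with the following result of Hacon--McKernan--Xu~\cite[Lemma~3.2]{HMX13}.

\begin{lem}\label{lem!hmx}
Let $Y$ be a smooth projective variety of dimension $d$, let $A$ be a Cartier divisor with $\abs{A}$ base point free and birational, and put $A'=2(2d+1)A$. Then every reduced divisor $\Sigma$ on $Y$ satisfies $\Sigma\cdot(A')^{d-1}\le2^d\vol(K_Y+\Sigma+A')$.
\end{lem}

The next proposition is the main step. Its bounded family does not depend on $\eps$.

\begin{prop}\label{prop!key}
For each $v>0$ there is a constant $C(v)>0$, depending only on $n$, $N$, and $v$, with the following property. If $G\ni x$ has dimension $d\ge1$ and cost $\gamma$, and if $(\mu L)^d\cdot G\le v$, then
\[
\mu\le C(v)\left(\gamma+\frac1\eps\right).
\]
\end{prop}

\begin{proof}
We may assume that $\gamma+N\le\mu$, since otherwise $\mu\le N(\gamma+1/\eps)$. In this proof, `bounded' means bounded in terms of $n$, $N$, and $v$, and $D_1\preceq D_2$ means that $D_2-D_1$ is pseudo-effective.

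Let $F$, $B_F$, $L_F$, and $R$ be as above. We are free to replace $F$ by a higher smooth projective model, pulling back $L_F$, $R$, and $K_F+B_F$: the conclusions of Lemmas~\ref{lem!disc} and~\ref{lem!R} are preserved. So we may assume that the restriction of $V$ to $F$ defines a morphism, birational onto its image $Y$, with $Y$ spanning its ambient projective space. Let $A$ be the pullback of a hyperplane. By~\eqref{eq!V} we have $A\preceq\mu L_F$, and so $\deg Y=A^d\le v$.

\subsubsection*{Step 1}
Write $B_F=B^+-B^-$, where $B^+$ and $B^-$ are effective with no common component, and let $\Sigma$ be the support of $B^+$. We show that $\Sigma\cdot A^{d-1}$ is bounded.

The coefficients of $B^+$ lie in $\frac1N\Z$, so $\Sigma\le NB^+$. By Lemma~\ref{lem!R}\eqref{R!eff} there is an effective divisor $Q$, all of whose components are contracted, with $B^-\le R+Q$. By Lemma~\ref{lem!R}\eqref{R!psef},
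\[
K_F+B^+\sim_\Q B^-\preceq\mu L_F+Q.
\]
Since $A$ is a nef and big Cartier divisor, $-K_F\preceq(d+1)A$. With $A'=2(2d+1)A$ we obtain
\[
K_F+\Sigma+A'\le N(K_F+B^+)-(N-1)K_F+A'\preceq k\mu L_F+NQ,
\]
where $k=N+(N-1)(d+1)+2(2d+1)$. The divisor $L_F$ is pulled back from the normalisation of $G$, and $Q$ is exceptional over that normalisation, so the right-hand side has volume at most $k^dv$. Lemma~\ref{lem!hmx} now bounds $\Sigma\cdot A^{d-1}$.

\subsubsection*{Step 2}
Let $\Sigma_Y\subset Y$ be the union of those images of components of $\Sigma$ that have codimension one. Both $Y$ and $\Sigma_Y$ have bounded degree, so the couples $(Y,\Sigma_Y)$ are parametrised by a scheme of finite type. We resolve this family and use Noetherian induction. This gives a resolution $\ov F\to Y$, a simple normal crossing divisor $\ov\Sigma$ on $\ov F$, and a very ample divisor $\ov A$ on $\ov F$, such that
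\begin{enumerate}
\item
$\ov\Sigma$ contains every prime divisor that is exceptional over $Y$ or maps into $\Sigma_Y$;
\item
$\ov A\preceq C_0\,\cO_Y(1)|_{\ov F}$, with $C_0$ bounded.
\end{enumerate}
Let $\ov B$ be the crepant transform of $B_F$ on $\ov F$; it exists because $N(K_F+B_F)\sim0$. A prime divisor of $\ov F$ outside $\ov\Sigma$ is a divisor on the normalisation of $Y$. It therefore appears on $F$, where it is not a component of $\Sigma$, and so its coefficient in $\ov B$ is at most $0$. Together with Lemma~\ref{lem!disc}, this shows that
\begin{equation}\label{eq!Bbar}
\ov B\le\ov\Sigma\qquad\text{and}\qquad N\ov B\text{ is integral.}
\end{equation}

Now replace $F$ by a model with a morphism $h\colon F\to\ov F$, so that $K_F+B_F=h^*(K_{\ov F}+\ov B)$. The divisors $h^*\ov A$ and $L_F$ are nef, and $h^*\ov A\preceq C_0\mu L_F$. Hence every effective $J\sim_\Q\lambda L_F$ satisfies
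\begin{equation}\label{eq!deg}
h_*J\cdot\ov A^{\,d-1}\le\lambda L_F\cdot(C_0\mu L_F)^{d-1}\le\frac{C_1\lambda}{\mu},\qquad\text{where }C_1=C_0^{d-1}v.
\end{equation}
As $\ov A$ is very ample, $C_1\lambda/\mu$ also bounds each coefficient of $h_*J$, and its multiplicity at each point.

\subsubsection*{Step 3}
Suppose that some component of $\ov B$ has coefficient $1$. It is an lc place of $(F,B_F)$, so by Lemma~\ref{lem!disc} its coefficient in $h_*L_F$ is at least $\eps$. Applying~\eqref{eq!deg} to $J=L_F$ gives
\[
\mu\le C_1/\eps.
\]

\subsubsection*{Step 4}
Otherwise $\ov B\le(1-\frac1N)\ov\Sigma$, by~\eqref{eq!Bbar}. Put $\lambda=\gamma+N+1$. The divisor $\lambda L_F-R$ is big by Lemma~\ref{lem!R}\eqref{R!psef}, so there is $J\sim_\Q\lambda L_F$ with $J\ge R$. Let $\ov J=h_*J$. Since $J$ is nef, the negativity lemma gives $J\le h^*\ov J$. Thus
\[
K_F+B_F+R\le h^*\Bigl(K_{\ov F}+\bigl(1-\tfrac1N\bigr)\ov\Sigma+\tfrac1N\bigl(N\ov J\bigr)\Bigr),
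\]
and by Lemma~\ref{lem!R}\eqref{R!one} the pair on the right is not klt. That pair is a convex combination of $(\ov F,\ov\Sigma)$, which is lc, and $(\ov F,N\ov J)$. So $(\ov F,N\ov J)$ is not klt, and $\ov J$ has multiplicity at least $1/N$ at some point. By~\eqref{eq!deg},
\[
\mu\le NC_1(\gamma+N+1)\le N(N+1)C_1\left(\gamma+\frac1\eps\right).
\]
In either case $\mu$ satisfies a bound of the required form.
\end{proof}

\subsection{Successive minima}
It remains to find a subvariety of small degree and small cost. For $t>0$, let $\Bs(t)$ be the intersection of the supports of all effective $D\sim_\Q L$ with $\mult_xD\ge t$; if there are none then $\Bs(t)=X$. The \emph{successive minima} of $L$ are the numbers
\[
\sigma_i=\inf\{t>0\mid\dim_x\Bs(t)\ge i\},\qquad i=1,\dots,n.
\]
They satisfy $\sigma=\sigma_1\le\dots\le\sigma_n<\infty$. (Our numbering is the reverse of that in~\cite{AI}.) We need two facts, both of which use that $x$ is very general. The first is the volume bound of Ambro--Ito~\cite{AI}. The second is the differentiation lemma of Ein--K\"uchle--Lazarsfeld~\cite[Proposition~2.3]{EKL}, in the form given in~\cite[Lemma~1.3]{Nak} and~\cite{AI}.

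\begin{thm}[Successive minima]\label{thm!minima}
$\phantom{x}$
\begin{enumerate}
\item\label{min!vol}
$L^n\le n!\,\sigma_1\cdots\sigma_n$.
\item\label{min!diff}
If $G$ is a component of $\Bs(t)$ through $x$, then $\mult_GD\ge\mult_xD-t$ for every effective $D\sim_\Q L$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem!gap}
Suppose that $1\le d<n$ and $\sigma_{d+1}>8\sigma_d$. Then there is a $d$-dimensional subvariety $G\ni x$, of cost $\gamma$, with
\[
L^d\cdot G\le4^nn!\,\sigma_d^{\,d}\qquad\text{and}\qquad\gamma\le\frac{5n}{\sigma_{d+1}}.
\]
\end{lem}

\begin{proof}
The set $\Bs(2\sigma_d)$ has dimension $d$ at $x$; let $G$ be a $d$-dimensional component through $x$. For $i>d$, Theorem~\ref{thm!minima}\eqref{min!diff} shows that every effective $D\sim_\Q L$ satisfies
\begin{equation}\label{eq!mult}
\mult_xD\ge\sigma_i/2\quad\Longrightarrow\quad\mult_GD\ge\sigma_i/2-2\sigma_d\ge\sigma_i/4.
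\end{equation}
For sufficiently divisible $k$, the set $\Bs(\sigma_i/2)$ is the base locus of the system of members of $\abs{kL}$ with multiplicity at least $k\sigma_i/2$ at $x$. This base locus has dimension less than $i$ at $x$. For $i=n,n-1,\dots,d+1$ in turn, let $kD_i$ be a general member of this system. Then $D_i$ contains no component through $x$ of $D_n\cap\dots\cap D_{i+1}$.

So the $D_i$ meet properly near $x$, and $G$ is a component of their intersection. Intersect them one at a time, discarding at each stage the components that miss $x$. Since $L$ is ample, this can only lower the degree. By~\eqref{eq!mult} and Theorem~\ref{thm!minima}\eqref{min!vol},
\[
(L^d\cdot G)\prod_{i>d}\frac{\sigma_i}4\le L^n\le n!\,\sigma_1\cdots\sigma_n,
\]
which gives the bound on the degree.

Near the generic point of $G$ the variety $X$ is smooth, $B$ is zero, and $\Bs(\sigma_{d+1}/2)$ equals $G$. By~\eqref{eq!mult}, the log canonical threshold $\gamma_0$ of $D_{d+1}$ at this point is at most $4n/\sigma_{d+1}$. We may take $k$ larger than this bound. By Bertini's theorem $kD_{d+1}$ is smooth away from the base locus and $\Sing X$, so near the generic point of $G$ the pair $(X,B+\gamma_0D_{d+1})$ is lc and has $G$ as its only lc centre. As $L$ is ample, the usual tie-breaking~\cite[\S8.7]{Kol} makes $G$ an exceptional centre with an arbitrarily small increase in $\gamma_0$.
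\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm!main}]
With $C(v)$ as in Proposition~\ref{prop!key}, define $\kappa_1=1$ and
\[
v_d=4^nn!\bigl((4n+N)\kappa_d\bigr)^d,\qquad\kappa_{d+1}=\max\{8\kappa_d,\,10nC(v_d)\}.
\]
Let $c$ be the least of $1$ and the numbers $1/(2C(v_d))$ for $1\le d\le n$. These constants depend only on $n$ and $N$. Suppose for a contradiction that $\sigma<c\eps$.

We claim that $\sigma_d\le\kappa_d\sigma$ for every $d$. This holds for $d=1$; assume it for some $d<n$. If $\sigma_{d+1}\le8\sigma_d$ then it holds for $d+1$. If not, take $G$ as in Lemma~\ref{lem!gap}. By~\eqref{eq!mu} we have $(\mu L)^d\cdot G\le v_d$, and Proposition~\ref{prop!key} gives
\[
\frac1\sigma\le\mu\le C(v_d)\left(\frac{5n}{\sigma_{d+1}}+\frac1\eps\right)<\frac{5nC(v_d)}{\sigma_{d+1}}+\frac1{2\sigma}.
\]
Hence $\sigma_{d+1}<10nC(v_d)\sigma$, which proves the claim.

Theorem~\ref{thm!minima}\eqref{min!vol} now gives $(\mu L)^n\le v_n$. Applying Proposition~\ref{prop!key} to $G=X$, which has cost $0$, we find that $1/\sigma\le\mu\le C(v_n)/\eps<1/(2\sigma)$. This is the required contradiction.
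\end{proof}

\section{Bounds for Fano varieties}\label{sec!app}
We now prove the theorems stated in the introduction. The pair $(X,B)$ is supplied by Birkar's boundedness of complements~\cite[Theorem~1.7]{B19}, in which the index does not depend on $\eps$.

\begin{thm}[Complements]\label{thm!compl}
For each $n$ and $\fR$ there is a positive integer $N_0$ with the following property. Let $(X,\Delta)$ be a projective klt pair of dimension $n$, with the coefficients of $\Delta$ in $\Phi(\fR)$ and with $-(K_X+\Delta)$ ample. Then there is a divisor $B\ge\Delta$ such that $(X,B)$ is lc and $N_0(K_X+B)\sim0$.
\end{thm}

\subsection{Log Fano pairs}
\begin{proof}[Proof of Theorem~\ref{thm!vol}]
By the base point free theorem, $-(K_X+\Delta)$ is the pullback of an ample divisor under a birational morphism. This morphism is crepant, so passing to its image preserves the hypotheses, the Seshadri constant, and the degree. We may therefore assume that $-(K_X+\Delta)$ is ample.

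Take $B$ and $N_0$ as in Theorem~\ref{thm!compl}, and put $L=B-\Delta\sim_\Q-(K_X+\Delta)$. This divisor is effective and ample. If $E$ is an lc place of $(X,B)$ then
\[
\ord_EL=a(E,X,\Delta)-a(E,X,B)\ge\eps,
\]
which is hypothesis~\eqref{hyp!place} of Theorem~\ref{thm!main}.

Let $P$ be a component of $L$, with coefficient $b$ in $B$ and $\delta$ in $\Delta$. If $b<1$ then $\delta<b\le1-1/N_0$. Only finitely many elements of $\Phi(\fR)$ lie in this range, and $b\in\frac1{N_0}\Z$. So there is a multiple $N$ of $N_0$, depending only on $n$ and $\fR$, for which $b-\delta\ge1/N$ whenever $b<1$. With this $N$, hypothesis~\eqref{hyp!coeff} holds as well. Theorem~\ref{thm!main} gives $\sigma(L)\ge c\eps$, and then $L^n\ge c^n\eps^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm!bir}]
Let $c=c(n,\{1\})$ and $C=2n/c$. If $m\ge C/\eps$ then $\sigma(-(m+1)K_X)>2n$, by Theorem~\ref{thm!vol}. Apply Lemma~\ref{lem!sep} with $D=M=-(m+1)K_X$.
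\end{proof}

\subsection{Varieties of Fano type}
If we measure $-K_X$ rather than $-(K_X+\Delta)$, no condition on the coefficients is needed.

\begin{cor}\label{cor!type}
For each $n$ there are constants $C,c>0$ with the following property. Let $(X,\Delta)$ be a projective $\eps$-lc pair of dimension $n$ with $-(K_X+\Delta)$ nef and big. Then $\abs{-mK_X}$ is birational for every integer $m\ge C/\eps$, and $\vol(-K_X)\ge c\eps^n$.
\end{cor}

\begin{proof}
After a small modification we may assume that $X$ is $\Q$-factorial. Choose $k\ge2$ with $\abs{-k(K_X+\Delta)}$ base point free, let $D$ be a general member, and put $\Delta^+=\Delta+\frac1kD$. Then $(X,\Delta^+)$ is $\frac\eps2$-lc and $K_X+\Delta^+\sim_\Q0$.

The variety $X$ is of Fano type and $-K_X$ is big, so by~\cite{BCHM} there is a $(-K_X)$-minimal model program $X\dashrightarrow Y$ that ends with $-K_Y$ nef and big. Every step is crepant for $K_X+\Delta^+$, and hence $Y$ is $\frac\eps2$-lc. Since $H^0(X,-mK_X)=H^0(Y,-mK_Y)$ for all $m\ge0$, the result follows from Theorems~\ref{thm!bir} and~\ref{thm!vol} applied to $Y$.
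\end{proof}

\subsection{Polarised surfaces}
To compare a Weil divisor with $-K_X$ we use a theorem of Bie~\cite[Theorem~1.3]{Bie}: if $X$ is a projective $\eps$-lc surface and $H$ is a nef and big integral Weil divisor, then $K_X+18\eps^{-3}H$ is pseudo-effective. Only Theorem~\ref{thm!surf} depends on this result.

\begin{proof}[Proof of Theorem~\ref{thm!surf}]
The surface $X$ is $\Q$-factorial and $\eps$-lc. The program in the proof of Corollary~\ref{cor!type} is now a morphism $X\to Y$. Let $P$ be the pullback of $-K_Y$. Then $-K_X-P$ is effective, and Theorem~\ref{thm!vol} gives $\sigma(P)\ge c_0\eps$ for an absolute constant $c_0>0$.

Put $\tau=18\eps^{-3}$. By Bie's theorem $\tau H-P$ is pseudo-effective, so
\[
H^2\ge P^2/\tau^2\ge(c_0/18)^2\eps^8.
\]
Let $m>4\tau/(c_0\eps)=72c_0^{-1}\eps^{-4}$ be an integer, and put $D=mH-K_X$. The divisor
\[
D-\frac m\tau P=\frac m\tau(\tau H-P)-K_X
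\]
is big, so there is $M\sim_\Q\frac m{\tau'}P$ with $M\le D$, for some rational $\tau'\le\tau$. Then $\sigma(M)>4$, and Lemma~\ref{lem!sep} shows that $\abs{K_X+D}=\abs{mH}$ is birational.
\end{proof}

\begin{eg}\label{eg!wps}
Let $p\ge2$ be even, let $X=\P(p^2-1,p^2+1,2p^3)$, and let $H$ be a Weil divisor of degree one. The fan of $X$ in $\Z^2$ has primitive generators
\[
v_1=(p^2+1,p),\qquad v_2=(1-p^2,p),\qquad v_3=(0,-1).
\]
Their convex hull lies between heights $-1$ and $p$, and it meets the horizontal axis inside $[-p,p]$. After scaling by $1/p$, its only interior lattice point is the origin. So $X$ is $\frac1p$-lc.

A Laurent monomial of degree zero has exponents $\langle u,v_1\rangle$, $\langle u,v_2\rangle$, $\langle u,v_3\rangle$ for some $u=(u_1,u_2)\in\Z^2$, and the first two of these differ by $2p^2u_1$. If $m<p^2(p^2-1)$ then the first two exponents of any monomial of degree $m$ lie in $[0,p^2)$, so the ratio of two such monomials has $u_1=0$. The image of $X$ under $\abs{mH}$ is then at most a curve. Thus birationality requires $m\ge p^4-p^2$, and the exponent $4$ in Theorem~\ref{thm!surf} is optimal.
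\end{eg}

\subsection{Notes on the constants}
We have determined the dependence on $\eps$, but not the dependence on the dimension. Our constants involve the index $N_0$ in Theorem~\ref{thm!compl} and the families of resolutions in Step~2 of Proposition~\ref{prop!key}, and we do not make them explicit. In high dimension they are necessarily extreme, even when $\eps=1$: Esser--Totaro--Wang~\cite{ETW} construct terminal Fano weighted hypersurfaces whose degrees decrease doubly exponentially with $n$.

\end{document}
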